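\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section} \numberwithin{theorem}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\begin{document}
\title[Limits of admissible metrics]{A conformally invariant finiteness theorem, and limits of admissible metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that for each $a>0$ only finitely many closed smooth four-manifolds carry a conformal class with positive Yamabe constant and total $\sigma_2$-curvature at least $a$. In every dimension $n\ge4$, and for $k\ge n/2$, we show that solutions of the $\sigma_k$-Yamabe problem with volume bounded below subconverge to a space with singularities of codimension at least four. The conformal class and the manifold are allowed to vary. Both results follow from an extension of the theorems of Cheeger and Naber from two-sided Ricci bounds to a one-sided bound on the Schouten tensor.
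\end{abstract}
\maketitle

\section{Introduction}

Throughout, $(M^n,g)$ is a complete, connected Riemannian manifold with $n\ge4$. We write $W$, $Ric$ and $R$ for its Weyl, Ricci and scalar curvatures, and
\begin{align*}
A=\frac{1}{n-2}\Big(Ric-\frac{R}{2(n-1)}g\Big)
\end{align*}
for its Schouten tensor. Let $\sigma_k(A)$ be the $k$-th elementary symmetric function of the eigenvalues of $A$, and let $\Gamma_k^+=\{\sigma_1>0,\dots,\sigma_k>0\}$. The metric is {\it $k$-admissible} if these eigenvalues lie in $\Gamma_k^+$ everywhere. For $k\ge n/2$ this forces $Ric>0$ \cite{GVW}.

In this range, every $k$-admissible metric on a closed manifold is conformal to an admissible solution of
\begin{align}\label{eqn}
\sigma_k(A)=1.
\end{align}
This is due to Chang-Gursky-Yang \cite{CGY2} for $(n,k)=(4,2)$, to Gursky-Viaclovsky \cite{GV07} for $k>n/2$, and to Li-Nguyen \cite{LN} for $k=n/2$. The solutions in a given conformal class form a compact set, unless the class is that of the round sphere. The estimates behind these theorems depend on a background metric. To learn from (\ref{eqn}) which manifolds carry admissible metrics, one needs estimates that do not, and these are the subject of this paper.

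The question is most natural in dimension four. There $\int\sigma_2(A)\,dv$ is a conformal invariant, and by \cite{CGY1} a conformal class contains a $2$-admissible metric exactly when this invariant and the Yamabe constant $Y(M,[g])$ are both positive. Our main result is the following.

\begin{theorem}\label{Main}
Let $a>0$. Up to diffeomorphism, only finitely many closed four-manifolds carry a metric $g$ such that
\vskip.05in\noindent $(i)$ $Y(M,[g])>0$, and
\vskip.05in\noindent $(ii)$ $\int_M\sigma_2(A)\,dv\ge a$.
\vskip.05in\noindent
Moreover, every such metric satisfies $\int_M|W|^2dv\le C(a)$.
\end{theorem}

\begin{remark}
Hyperbolic manifolds show that $(i)$ is needed. One cannot weaken $(ii)$ to $\int\sigma_2(A)\,dv>0$, because Ozuch \cite{Ozuch} has constructed positive Einstein metrics on infinitely many four-manifolds.
\end{remark}

In higher dimensions we do not obtain finiteness, but we do control how solutions degenerate. A point of a Gromov-Hausdorff limit of $n$-manifolds is {\it regular} if all of its tangent cones are $\R^n$, and {\it singular} otherwise.

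\begin{theorem}\label{Main2}
Let $k\ge n/2$ and $v>0$. Let $(M_i^n,g_i)$ be closed and $k$-admissible, with $\sigma_k(A_{g_i})\ge1$ and $\vol(M_i)\ge v$. Then a subsequence converges in the Gromov-Hausdorff sense to a compact space of Hausdorff dimension $n$, whose singular set has Hausdorff dimension at most $n-4$.
\end{theorem}

The bound $n-4$ is attained by positive K\"ahler-Einstein surfaces degenerating to orbifolds, and for $n\ge6$ by their Einstein products with spheres.

\subsection{Prior results}

Theorem \ref{Main} is a finiteness counterpart of the conformally invariant sphere theorem of \cite{CGY3}. The closest earlier result is that of Chang-Qing-Yang \cite{CQY}, which builds on Tian-Viaclovsky \cite{TV}. They proved finiteness under $(i)$, $(ii)$ and two further hypotheses: that $g$ is Bach-flat, and that $\int|W|^2dv$ is bounded. Here the first hypothesis is removed, and the second becomes a conclusion.

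Within a fixed conformal class, and for $k>n/2$, degenerating admissible metrics are described in \cite{GV07} and \cite{TW09}. Upper bounds for the volume under a lower bound on $\sigma_k$ are studied in \cite{GV04} and \cite{Lai}.

For non-collapsed metrics with {\it two-sided} Ricci bounds, Cheeger and Naber \cite{CN} proved that singularities have codimension four. They deduced diffeomorphism finiteness in dimension four when the diameter is bounded, removing the $L^2$ curvature hypothesis of Anderson-Cheeger \cite{AC}. Jiang and Wei \cite{JW} proved finiteness with only a lower Ricci bound, but they keep an $L^{n/2}$ bound on the curvature. With a lower Ricci bound alone, both theorems of Cheeger-Naber fail. Singularities of codimension two occur, and Perelman \cite{Per} found non-collapsed four-manifolds with $Ric>0$, bounded diameter and arbitrarily large second Betti number. Admissibility gives no upper bound on the Ricci curvature, so these results do not cover our setting.

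\subsection{Outline of proof}

We first solve $\Delta f=\sigma_1(A)$ on a ball. Using only $\sigma_2(A)\ge0$ and the lower Ricci bound, we estimate $\nabla f$ in $L^q$, for some $q>2$, by the $L^1$-norm of the scalar curvature (Theorem \ref{integral}). This plays the role of the integral gradient estimate in \cite{GV07}, but it involves no background metric. It prevents the curvature from concentrating in codimension two.

Next we prove an $\epsilon$-regularity theorem (Theorem \ref{epsreg}). If the Ricci curvature tends to zero in the weak norm that this estimate controls, then the limit is smooth and Ricci-flat near each point of density close to one. The difficulty is that harmonic coordinates need not be uniformly bi-Lipschitz.

Now $\sigma_2(A)\ge0$ implies that the scalar curvature is controlled by the Ricci curvature in any $n-2$ orthogonal directions. The $\epsilon$-regularity theorem therefore applies to limits with $n-2$ symmetries. Together with the slicing theorem of \cite{CN}, this rules out singularities of codimension two and three.

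In dimension four we can then cut the manifold into boundedly many controlled pieces, joined by necks. Finally, we bound the diameter in terms of the volume in the borderline case $k=n/2$, where Myers' theorem gives nothing.

\subsection{More general curvature conditions}

Equation (\ref{eqn}) is used only for the diameter bound. For $0\le\lambda\le1$ put
\begin{gather*}
A_\lambda=A+\lambda g,\qquad J=\tr A_\lambda,\\
Ric_\lambda=Ric+2(n-1)\lambda g=(n-2)A_\lambda+Jg,
\end{gather*}
and consider the condition
\begin{align}\tag{$H_\lambda$}
|A_\lambda|\le J\quad\text{and}\quad Ric_\lambda\ge0.
\end{align}
The first inequality says that $A_\lambda\in\overline{\Gamma}{}_2^+$, and it implies the second when $n=4$. By \cite{GVW}, both hold if $A_\lambda\in\overline{\Gamma}{}_k^+$ with $k\ge n/2$. If $g$ satisfies $(H_\lambda)$, then it satisfies $(H_1)$, and $r^{-2}g$ satisfies $(H_{\lambda r^2})$ for $r\le 1$.

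\begin{theorem}\label{codim}
Let $(X,p)$ be a pointed limit of manifolds $(M_i^n,g_i,p_i)$ which satisfy $(H_1)$ and $\vol B(p_i,1)\ge v>0$. Then every tangent cone of $X$ that splits off $\R^{n-3}$ is $\R^n$. In particular, the singular set of $X$ has Hausdorff dimension at most $n-4$.
\end{theorem}

\begin{theorem}\label{finite}
Given $v,D>0$, there are only finitely many diffeomorphism types of closed four-manifolds with $A+g\in\overline{\Gamma}{}_2^+$, $\vol(M)\ge v$ and $\diam(M)\le D$.
\end{theorem}

A two-sided Ricci bound implies $(H_1)$ after scaling. So these theorems extend the dimension estimate and the finiteness theorem of \cite{CN}.

\section{Integral estimates}

For a ball $B=B(x,r)$ we write $\theta B=B(x,\theta r)$ and
\begin{align*}
\|\varphi\|_{p,B}=\Big(\frac1{\vol B}\int_B|\varphi|^p\,dv\Big)^{1/p},\qquad p>0.
\end{align*}
Constants $C,c>0$ depend only on $n$ unless we say otherwise. In this section $Ric\ge-2(n-1)g$, $r\le10$ and $3B\ne M$. We then have volume doubling, the Poincar\'e inequality, and the Sobolev inequality
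\begin{align}\label{sob}
\|\varphi\|_{n/(n-1),B}\le Cr\|\nabla\varphi\|_{1,B},\qquad\varphi\in W_0^{1,1}(B);
\end{align}
see \cite{SC}. Harmonic functions satisfy $\sup_{B/2}|\nabla h|\le C\|\nabla h\|_{2,B}$. We also need a standard estimate for $L^1$ data.

\begin{lemma}\label{weak}
If $w\in W_0^{1,2}(B)$ and $\Delta w=F$ is bounded, then for all $t>0$
\begin{align*}
\vol\{|\nabla w|>t\}\le Ct^{-1}r\|F\|_{1,B}\vol B.
\end{align*}
In particular, $\|\nabla w\|_{1/2,B}\le Cr\|F\|_{1,B}$.
\end{lemma}

\begin{proof}
Scale so that $r=1$, and let $w_t$ be the truncation of $w$ at $\pm t$. Then $\int|\nabla w_t|^2\le t\int|F|$, and so $\int w_t^2\le Ct\int|F|$. Hence each of the sets $\{|w|>t\}$ and $\{|w|\le t,\ |\nabla w|>t\}$ has volume at most $Ct^{-1}\int|F|$.
\end{proof}

The next theorem is the main estimate. The identity (\ref{id1}) below is a pointwise form of the argument of De Lellis-Topping \cite{DT}, whose relation to $\sigma_2$ was observed by Ge-Wang \cite{GW}. The conclusion resembles the gradient estimates for $2$-convex functions in \cite{TW99}, although $f$ need not be $2$-convex.

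\begin{theorem}\label{integral}
Assume $(H_\lambda)$, and let $f\in W_0^{1,2}(B)$ solve $\Delta f=J$. Then
\begin{align*}
\|\nabla f\|_{q,B/2}\le Cr\|J\|_{1,B},\qquad\text{where } q=\frac{2n}{n-1}.
\end{align*}
\end{theorem}

\begin{proof}
Scale so that $r=1$. Let $T=Jg-A_\lambda$ and $\Phi=A_\lambda-\nabla^2f$. The Bianchi identity gives $\dv A_\lambda=dJ$, so
\begin{align*}
\dv T=0,\qquad\tr\Phi=0,\qquad\dv\Phi=-Ric(\nabla f,\cdot).
\end{align*}
Since $\langle T,\Phi\rangle=-\langle A_\lambda,\Phi\rangle$, we obtain
\begin{align}\label{id1}\begin{split}
\dv\big((T-\Phi)\nabla f\big)&=\langle T-\Phi,A_\lambda-\Phi\rangle+Ric(\nabla f,\nabla f)\\
&=J^2-|A_\lambda|^2+|\Phi|^2+Ric(\nabla f,\nabla f)\\
&\ge|\Phi|^2-C|\nabla f|^2.
\end{split}\end{align}
Also, $Ric_\lambda\ge0$ and $n\ge4$ give $A_\lambda\ge-\frac12Jg$. With $\nu=\nabla f/|\nabla f|$, it follows that
\begin{align}\label{id2}
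\dv(|\nabla f|\nabla f)=|\nabla f|\big(J+\nabla^2f(\nu,\nu)\big)\ge|\nabla f|\big(\tfrac12J-|\Phi|\big).
\end{align}

Let $0\le\varphi\le1$ be compactly supported in $B$, equal to $1$ on $B/2$, and satisfy $|\nabla\varphi|\le4$. With all norms taken over $B$, put
\begin{gather*}
I_0=\|\varphi^{3n}|\nabla f|^2\|_1,\qquad I_1=\|\varphi^{3n+1}(J+|\Phi|)|\nabla f|\|_1,\\
I_2=\|\varphi^{3n+2}|\Phi|^2\|_1.
\end{gather*}
Multiply (\ref{id1}) by $\varphi^{3n+2}$ and (\ref{id2}) by $\varphi^{3n+1}$, and integrate by parts. Since $|T|\le CJ$, this gives
\begin{align*}
I_2\le C(I_0+I_1),\qquad I_1\le C\big(I_0+\sqrt{I_0I_2}\big).
\end{align*}
Therefore $I_1+I_2\le CI_0$.

Let $\psi=\varphi^{3n+1}|\nabla f|^2$. As $|\nabla^2f|\le J+|\Phi|$, we have $\|\nabla\psi\|_1\le C(I_0+I_1)$. By (\ref{sob}) and H\"older's inequality, with $\theta=3n/(3n+1)$,
\begin{align*}
\|\psi\|_{\frac n{n-1}}\le CI_0=C\big\|\psi^\theta|\nabla f|^{2(1-\theta)}\big\|_1\le C\|\psi\|_{\frac n{n-1}}^\theta\|\nabla f\|_{1/2}^{2(1-\theta)}.
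\end{align*}
Here we used $\theta\frac{n-1}n+4(1-\theta)=1$. Thus $\|\psi\|_{n/(n-1)}\le C\|\nabla f\|_{1/2}^2$, and Lemma \ref{weak} finishes the proof.
\end{proof}

From now on $q=2n/(n-1)$. All that matters is that $q>2$. Define
\begin{align*}
\cR_r(y)=\sup_{0<s\le r}s\,\|Ric\|_{1,B(y,s)}.
\end{align*}

\begin{corollary}\label{maximal}
Under $(H_\lambda)$, $\ \|\cR_{r/6}\|_{q,B/6}\le Cr\big(\lambda+\|J\|_{1,B}\big)$.
\end{corollary}

\begin{proof}
Let $y\in B/6$ and $s\le r/6$. Testing $\Delta f=J\ge0$ with a cut-off function gives $s\|J\|_{1,B(y,s)}\le C\|\nabla f\|_{1,B(y,2s)}$. Now use $|Ric|\le C(J+\lambda)$, the maximal function theorem and Theorem \ref{integral}.
\end{proof}

The second consequence bounds $J$ by the Ricci curvature in $n-2$ directions, even if these directions become dependent on a small set. Fix a smooth $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.

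\begin{corollary}\label{directions}
Assume $(H_\lambda)$. Let $u^1,\dots,u^{n-2}$ be smooth on $B$ with $|\nabla u^a|\le L$. For $d>0$ put $\psi=\chi\big(d^{-1}\det\langle\nabla u^a,\nabla u^b\rangle\big)$. Then
\begin{align*}
\|J\|_{1,B/4}\le{}&C(n,L,d)\sum_a\|Ric_\lambda(\nabla u^a,\nabla u^a)\|_{1,B/4}\\
&+C\big\|\psi+r|\nabla\psi|\big\|_{2,B}\|J\|_{1,B}.
\end{align*}
\end{corollary}

\begin{proof}
The trace of $A_\lambda$ on a $2$-plane is at most $\sqrt2J$. So the trace of $Ric_\lambda$ on an $(n-2)$-plane is at least $(n-2)(2-\sqrt2)J$. This bounds $(1-\psi)J$ pointwise by $C(n,L,d)\sum_aRic_\lambda(\nabla u^a,\nabla u^a)$.

For the remaining part, take a cut-off $\varphi$ supported in $B/2$ and equal to $1$ on $B/4$. Then $\int\varphi\psi J=-\int\langle\nabla(\varphi\psi),\nabla f\rangle$, and we apply Theorem \ref{integral}.
\end{proof}

\section{Local regularity}

We call a convergent sequence $(M_i^n,g_i,p_i)\to(X,p)$ {\it non-collapsed} if $Ric_{g_i}\ge-2(n-1)g_i$ and $\inf_i\vol B(p_i,1)>0$. We use the following facts from \cite{Col}, \cite{CC96} and \cite{CC97}. Volumes of balls converge, and tangent cones of $X$ are metric cones. The volume density $\Theta\le1$ of $X$ is lower semicontinuous. It equals $1$ exactly at the regular points, and these are dense. The points at which no tangent cone splits off $\R^{j+1}$ form a set of Hausdorff dimension at most $j$.

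This section proves the following theorem, in which $(H_\lambda)$ is not assumed.

\begin{theorem}\label{epsreg}
There is $\epsilon_0=\epsilon_0(n)>0$ with the following property. Let $(M_i,g_i,p_i)\to(X,p)$ be non-collapsed, with $\Theta(p)>1-\epsilon_0$. Suppose that $\|\cR_r\|_{q,B(p_i,r)}\to0$ for some $r>0$. Then $X$ is a smooth Ricci-flat manifold near $p$.
\end{theorem}

\subsection{Harmonic coordinates}

The {\it Gram matrix} of a map $v$ to $\R^n$ is $G=(\langle\nabla v^a,\nabla v^b\rangle)$. The transformation theorem and the canonical Reifenberg theorem of Cheeger-Jiang-Naber give the following.

\begin{lemma}[{\cite[Section 7]{CJN}}]\label{charts}
For each $\eta>0$ there is $\epsilon>0$ such that the following holds for any non-collapsed sequence with $\Theta(p)>1-\epsilon$. Multiply the metrics by a sufficiently large constant. Then for large $i$ there are harmonic maps $u_i:B(p_i,10)\to\R^n$, with $u_i(p_i)=0$, such that:
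\vskip.05in\noindent $(i)$ $u_i$ is a diffeomorphism onto its image, and is bi-H\"older uniformly in $i$. The image of $B(p_i,1)$ contains $U=\{|x|<1/2\}$.
\vskip.05in\noindent $(ii)$ For each $B=B(y,s)$ with $y\in B(p_i,5)$ and $s\le5$, there is $T_B\in GL(n)$ such that the Gram matrix of $v=T_Bu_i$ has mean $I$ over $B$, and
\begin{align*}
\sup_B|\nabla v^a|\le2,\qquad s\|\nabla^2v\|_{2,B}\le\eta.
\end{align*}
For $B=B(p_i,5)$ one has $T_B=I$.
\end{lemma}

We will take $\eta$ small, depending only on $n$. After the rescaling we may assume that $\cR=\cR_2$ tends to zero in $L^q(B(p_i,5))$. Until the last subsection we omit the index $i$.

The matrix $T_B$ is unique up to $O(n)$, so we may define
\begin{align*}
E(B)=\|\nabla^2(T_Bu)\|_{2,B},\qquad H(y)=\lim_{s\to0}E(B(y,s)).
\end{align*}
Thus $H(y)=|\nabla^2(Tu)|(y)$, where $T$ is chosen to make $d(Tu)$ an isometry at $y$. In particular, $H$ is continuous. Let $v=T_Bu$ have Gram matrix $G$. On $B$ we have
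\begin{align}\label{compare}
|\nabla G|\le C|\nabla^2v|\le CH,\qquad H\le C|\nabla G|\ \text{ where }|G-I|\le\tfrac12.
\end{align}
The last inequality follows from
\begin{align}\label{koszul}
2\nabla^2v^a(\nabla v^b,\nabla v^c)=\langle\nabla G^{ab},\nabla v^c\rangle+\langle\nabla G^{ac},\nabla v^b\rangle-\langle\nabla G^{bc},\nabla v^a\rangle.
\end{align}
The Poincar\'e inequality gives
\begin{align}\label{osc}
\|G-I\|_{2,B}\le CsE(B)\le C\eta.
\end{align}
So $|T_{B'}T_B^{-1}|\le2$ in operator norm when $B'\subset B$ have a fixed ratio of radii and $\eta$ is small. Iterating over dyadic radii, we get
\begin{align}\label{crude}
E(B(z,s'))\le C(s/s')^nE(B)\qquad\text{for } z\in B/2,\ s'\le s/2.
\end{align}

\begin{lemma}\label{split}
Let $B=B(y,s)$ with $y\in B(p,2)$ and $s\le1$. Then $G=h+w$ on $B$, where $\sup_{B/2}|\nabla h|\le CE(B)$ and, for all $t>0$,
\begin{align*}
\vol\{|\nabla w|>t\}\le Ct^{-1}\big(\eta E(B)+\inf_B\cR\big)\vol B.
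\end{align*}
\end{lemma}

\begin{proof}
Take $h$ harmonic and $w\in W_0^{1,2}(B)$. Then $\|\nabla h\|_{2,B}\le\|\nabla G\|_{2,B}\le CE(B)$, which gives the first bound. Bochner's formula reads
\begin{align}\label{bochner}
\Delta G^{ab}=2\langle\nabla^2v^a,\nabla^2v^b\rangle+2Ric(\nabla v^a,\nabla v^b).
\end{align}
Hence $s\|\Delta w\|_{1,B}\le C\big(sE(B)^2+\inf_B\cR\big)$. Since $sE(B)\le\eta$, Lemma \ref{weak} gives the second bound.
\end{proof}

\subsection{Higher integrability}

We use a level set argument in the manner of Caffarelli-Peral \cite{CP}, renormalizing the coordinates on each ball.

\begin{proposition}\label{reverse}
There is $\eta_0(n)>0$ such that if $\eta\le\eta_0$, then every $B=B(x,r)$ with $x\in B(p,1)$ and $r\le1$ satisfies
\begin{align*}
\|H\|_{q,B/4}\le C\big(E(B)+\|\cR\|_{q,B}\big).
\end{align*}
\end{proposition}

\begin{proof}
Let $r/4\le a<b\le r/2$, and write $B_a=B(x,a)$ and $B_b=B(x,b)$. By (\ref{crude}),
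\begin{align*}
E(B(y,s))\le t_0:=C\Big(\frac r{b-a}\Big)^nE(B)
\end{align*}
whenever $y\in B_a$ and $(b-a)/10\le s\le b-a$.

Let $t>t_0$. If $y\in B_a$ and $H(y)>t$, there is a largest $s<(b-a)/10$ with $E(B(y,s))=t$. By Vitali's lemma we find disjoint balls $D_j\subset B_b$ such that
\begin{align*}
E(D_j)=t,\qquad E(10D_j)\le t,\qquad B_a\cap\{H>t\}\subset\bigcup_j5D_j.
\end{align*}
By (\ref{compare}), $t^2\vol D_j\le C\int_{D_j}H^2$. We may absorb the part of this integral where $H\le ct$, so
\begin{align}\label{sumD}
\sum_j\vol D_j\le Ct^{-2}\int_{B_b\cap\{H>ct\}}H^2.
\end{align}

Apply Lemma \ref{split} on $10D_j$. By (\ref{compare}) there is $C_0(n)\ge1$ such that at each point of $5D_j$ with $H>C_0t$, either $|G-I|>1/2$ or $|\nabla w|>t$. If $5D_j$ contains a point where $\cR\le\eta_0t$, then by (\ref{osc}) and Lemma \ref{split} these two sets have volume at most $C\eta_0\vol D_j$. With (\ref{sumD}), this gives
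\begin{align*}
\vol\big(B_a\cap\{H>C_0t\}\big)\le\frac{C\eta_0}{t^2}\int_{B_b\cap\{H>ct\}}H^2+\vol\big(B\cap\{\cR>\eta_0t\}\big).
\end{align*}
Multiply by $t^{q-1}$ and integrate over $t>t_0$. Because $q>2$, we obtain
\begin{align*}
\int_{B_a}H^q\le C\eta_0\int_{B_b}H^q+C\eta_0^{-q}\int_B\cR^q+C\Big(\frac r{b-a}\Big)^{nq}E(B)^q\vol B.
\end{align*}
Fix $\eta_0$ so that $C\eta_0\le1/2$. The integrals are finite, since $H$ is continuous. The usual iteration over radii \cite[Chapter V, Lemma 3.1]{Gia} therefore removes the first term on the right.
\end{proof}

\begin{lemma}\label{decay}
There is $\theta=\theta(n)\in(0,1/4)$ such that, for $\eta$ small enough and $B$ as in Proposition \ref{reverse},
\begin{align*}
E(\theta B)\le\theta^{-1/2}E(B)+C(n,\eta)\|\cR\|_{q,B}.
\end{align*}
\end{lemma}

\begin{proof}
Write $E=E(B)$ and $N=\|\cR\|_{q,B}$. Lemma \ref{split} and Proposition \ref{reverse} give
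\begin{align*}
\|\nabla w\|_{1/2,B/4}\le C(\eta E+N),\qquad\|\nabla w\|_{q,B/4}\le C(E+N).
\end{align*}
By interpolation, $\|\nabla w\|_{2,B/4}\le C\eta^\gamma E+C(n,\eta)N$ for some $\gamma=\gamma(n)>0$. After decreasing $\gamma$, the same bound holds for $H\cdot\mathbf 1_{\{|G-I|>1/2\}}$, by (\ref{osc}), Proposition \ref{reverse} and H\"older's inequality.

If $\eta$ is small in terms of $\theta$, then $|T_{\theta B}T_B^{-1}|\le2$, and (\ref{compare}) gives
\begin{align*}
E(\theta B)\le CE+C\theta^{-n/2}\big(\eta^\gamma E+C(n,\eta)N\big).
\end{align*}
Choose $\theta$ with $2C\le\theta^{-1/2}$, and then $\eta$ with $\eta^\gamma\le\theta^{n/2}$.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem \ref{epsreg}]
Let $G_i$ be the Gram matrix of $u_i$ itself. For fixed $j$, Lemma \ref{decay} gives
\begin{align*}
\theta^jE(B(y,\theta^j))\le\eta\theta^{j/2}+o(1)\quad\text{as }i\to\infty,
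\end{align*}
uniformly in $y\in B(p_i,1)$. Apply (\ref{osc}) at the radii $1,\theta,\dots,\theta^j$ and sum the geometric series. Up to $o(1)$, the mean of $G_i$ over $B(y,\theta^j)$ is then within $C\eta$ of $I$, and the $L^2$ oscillation of $G_i$ there is at most $C\eta\theta^{j/2}$. Since $j$ is arbitrary, there is $C_1=C_1(n)$ such that the sets
\begin{align*}
Z_i=\{y\in B(p_i,1):|G_i-I|>C_1\eta\}
\end{align*}
have volume tending to zero. We may assume $C_1\eta<1/4$. By Proposition \ref{reverse}, $H_i$ is bounded in $L^q(B(p_i,1))$, so
\begin{align}\label{bad}
\int_{Z_i}(1+H_i)^2\,dv_{g_i}\to0.
\end{align}

Use $u_i$ as coordinates on $U$. Then $G_i$ is the inverse matrix of the metric, and $dx\le C\,dv_{g_i}$. Put $\tilde G_i=I+\chi(4|G_i-I|)(G_i-I)$. This equals $G_i$ off $Z_i$, and it satisfies $|\tilde G_i-I|\le1/2$ and $|\partial\tilde G_i|\le CH_i$. A subsequence converges weakly in $W^{1,q}(U)$, and almost everywhere, to some $G$ with $|G-I|\le C_1\eta$.

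Let $\alpha(G)=(\det G)^{-1/2}G$. By (\ref{koszul}), equation (\ref{bochner}) without its Ricci term has the form
\begin{align}\label{system}
\partial_c\big(\alpha^{cd}(G)\partial_dG\big)=Q(G,\partial G),
\end{align}
where $Q$ is quadratic in $\partial G$ and smooth in $G>0$. Our hypothesis implies that $Ric_{g_i}\to0$ in $L^1(B(p_i,1))$. Together with (\ref{bad}), this shows that
\begin{align}\label{approx}
\int_U\Big(\alpha^{cd}(\tilde G_i)\,\partial_d\tilde G_i\cdot\partial_c\zeta_i+Q(\tilde G_i,\partial\tilde G_i)\cdot\zeta_i\Big)dx\to0
\end{align}
for all compactly supported Lipschitz $\zeta_i$ such that $|\zeta_i|$ and $|\partial\zeta_i|/(1+H_i)$ are uniformly bounded.

Take $\zeta_i=\varphi(\tilde G_i-G')$, where $\varphi\ge0$ is a cut-off and $G'$ is a smooth approximation of $G$. The terms $Q(\tilde G_i,\partial\tilde G_i)$ are bounded in $L^{q/2}$, so (\ref{approx}) yields
\begin{align*}
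\limsup_i\int_U\varphi|\partial(\tilde G_i-G')|^2\le C(\varphi)\big(\|G-G'\|_{W^{1,2}}+\|G-G'\|_{L^{q/(q-2)}}\big).
\end{align*}
Hence $\tilde G_i\to G$ strongly in $W^{1,2}_{loc}$, and $G$ is a weak solution of (\ref{system}). This is a diagonal system with quadratic growth, and $G$ has small oscillation. So $G$ is H\"older continuous, and then smooth \cite[Chapters VI, VII]{Gia}.

The equations $\Delta u_i=0$ pass to the limit in the same way. Thus the coordinates are harmonic for $\bar g=G^{-1}$. Comparing (\ref{system}) with Bochner's formula for $\bar g$ shows that $Ric_{\bar g}=0$.

It remains to identify $\bar g$ with the metric of $X$. By Lemma \ref{charts}$(i)$, we may assume that $u_i$ converges to a homeomorphism $u_\infty$ onto its image. The norm of $du_i$, measured with $g_i$ and $\bar g$, is bounded and tends to $1$ in measure. By the segment inequality \cite{CC96}, $u_\infty$ is locally $1$-Lipschitz.

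Conversely, let $z_i\to z\in X$ and $\ell_i=d(z_i,\cdot)\circ u_i^{-1}$. These functions converge uniformly to $\ell=d(z,\cdot)\circ u_\infty^{-1}$. Since $|du_i^{-1}|\,|\det du_i|\le C$, we have $|\partial\ell_i|\,dx\le C\,dv_{g_i}$. So the part of $\partial\ell_i$ supported on $Z_i$ tends to zero in $L^1$. Off $Z_i$ we have $\tilde G_i^{cd}\partial_c\ell_i\partial_d\ell_i\le1$. It follows that $|d\ell|_{\bar g}\le1$. Therefore $u_\infty$ is a local isometry.
\end{proof}

\section{The singular set}

By a {\it blow-up limit} we mean the limit of a non-collapsed sequence in which $g_i$ satisfies $(H_{\lambda_i})$ and $\lambda_i\to0$. The tangent cones in Theorem \ref{codim} are blow-up limits, and so are tangent cones of blow-up limits. We decrease $\epsilon_0(n)$ once more in the next proof.

\begin{proposition}\label{smooth}
Let $X$ be a blow-up limit, and let $p\in X$ have $\Theta(p)>1-\epsilon_0$. Suppose that either
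\vskip.05in\noindent $(i)$ $X=\R^{n-2}\times\Sigma$, or
\vskip.05in\noindent $(ii)$ $X=\R^{n-3}\times C(Z)$, and $p$ is not on the axis $\R^{n-3}\times\{\mathrm{vertex}\}$.
\vskip.05in\noindent
Then $X$ is smooth and Ricci-flat near $p$.
\end{proposition}

\begin{proof}
Let $p_i\to p$, and rescale as in Lemma \ref{charts}. We first bound
\begin{align*}
m(y,s)=s^2\|J\|_{1,B(y,s)}.
\end{align*}
For $B=B(y,s)\subset B(p_i,1)$, apply Corollary \ref{directions} to $n-2$ components of $v=T_Bu_i$, with $d=1/4$. By (\ref{osc}) and the Hessian bound, $\|\psi+s|\nabla\psi|\|_{2,B}\le C\eta$. Integrating (\ref{bochner}) against a cut-off gives $s^2\|Ric_{\lambda_i}(\nabla v^a,\nabla v^a)\|_{1,B/4}\le C$. Thus
\begin{align}\label{absorb}
m(y,s/4)\le C+C\eta\,m(y,s).
\end{align}
Let $m^*<\infty$ be the supremum of $m(y,s)$ over all pairs with $d(p_i,y)+4s\le1$. Cover such a ball by boundedly many balls $B(z,s/16)$ with $z\in B(y,s)$. The pairs $(z,s/4)$ are again allowed, so (\ref{absorb}) gives $m^*\le C+C\eta m^*$. For $\eta$ small we conclude that $m^*\le C$, uniformly in $i$.

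Now we use the symmetries of $X$. In case $(i)$ take the $n-2$ linear coordinates, and set $c_a=0$. In case $(ii)$ take the $n-3$ linear coordinates, with $c_a=0$, and half the squared distance from a point of the axis, with $c_a=1$. By \cite{CC96}, on any fixed ball these are limits of smooth functions $b_i^a$ on $M_i$ with bounded gradients and
\begin{align*}
\Delta b_i^a=nc_a,\qquad\nabla^2b_i^a-c_ag_i\to0\ \text{ in }L^2.
\end{align*}
Their Gram determinants converge in $L^1$. The limit is $1$ in case $(i)$, and the squared distance from the axis in case $(ii)$. For $b=b_i^a$ and $c=c_a$, Bochner's formula reads
\begin{align*}
\dv\big((\nabla^2b-cg)\nabla b\big)=|\nabla^2b-cg|^2+Ric(\nabla b,\nabla b).
\end{align*}
Hence $Ric_{\lambda_i}(\nabla b_i^a,\nabla b_i^a)\to0$ in $L^1_{loc}$.

Choose $s,d>0$ so small that the limiting determinant exceeds $3d$ on $B(p,2s)$. Apply Corollary \ref{directions} to the $b_i^a$ on $B(p_i,s)$. The function $\psi$ is supported on a set whose volume tends to zero, and $|\nabla\psi|$ is bounded by a constant plus a term tending to zero in $L^2$. So $\psi\to0$ in $W^{1,2}$. Since $m^*\le C$, we get $\|J\|_{1,B(p_i,s/4)}\to0$. Corollary \ref{maximal} and Theorem \ref{epsreg} now apply.
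\end{proof}

A harmonic map $u:B(x,r)\to\R^{n-2}$ is {\it $\epsilon$-splitting} if $|\nabla u|\le1+\epsilon$, and both $\|G-I\|_{2}$ and $r\|\nabla^2u\|_{2}$ are at most $\epsilon$ on $B(x,r)$. The slicing theorem requires only a lower Ricci bound:

\begin{theorem}[Cheeger-Naber \cite{CN}]\label{slicing}
For each $\epsilon>0$ there is $\delta(n,\epsilon)>0$ with the following property. Let $Ric\ge-\delta g$, and let $u:B(p,2)\to\R^{n-2}$ be $\delta$-splitting with $u(p)=0$. Then for all $\xi$ in the unit ball of $\R^{n-2}$ outside a set of measure $\epsilon$, for all $x\in u^{-1}(\xi)\cap B(p,1)$ and for all $r\le1$, there is $T\in GL(n-2)$ such that $Tu$ is $\epsilon$-splitting on $B(x,r)$.
\end{theorem}

The next proof follows the blow-up argument of \cite{CN}, with a volume radius in place of the harmonic radius.

\begin{proposition}\label{two}
A blow-up limit $X=\R^{n-2}\times\Sigma$ has no singular points.
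\end{proposition}

\begin{proof}
Suppose $p\in\{0\}\times\Sigma$ is singular, and fix $0<\epsilon_1<\min\{\epsilon_0,1-\Theta(p)\}$. Let $\cV_i(x,r)$ be the Bishop-Gromov volume ratio of $M_i$ relative to constant curvature $-2\lambda_i$, and put
\begin{align*}
\rho_i(x)=\sup\{r\le1:\cV_i(x,r)\ge1-\epsilon_1\}.
\end{align*}
Let $p_i\to p$. There are $\delta_i$-splitting maps $b_i$ on $B(p_i,2)$, with $\delta_i\to0$, which converge to the projection $X\to\R^{n-2}$. Theorem \ref{slicing} provides values $\xi_i\to0$ for which its conclusion holds with $\epsilon=\epsilon_i'\to0$. Let $S_i=b_i^{-1}(\xi_i)\cap B(p_i,1)$.

We claim that every $z=(0,z')\in B(p,1)$ with $\Theta(z)>1-\epsilon_0$ is a limit of points of $S_i$. Take the charts $u_i\to u_\infty$ of Lemma \ref{charts} at $z$. The maps $u_i^{-1}\circ u_\infty$ lift a small disc in $\R^{n-2}\times\{z'\}$ continuously to $M_i$. Their compositions with $b_i$ converge uniformly to the identity of the disc. By degree theory they take the value $\xi_i$, and the claim follows.

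Regular points are dense in $\{0\}\times\Sigma$, so $p$ is also a limit of points of $S_i$. Along these points $\rho_i\to0$, because $\Theta(p)<1-\epsilon_1$. Choose $x_i\in S_i$ at which $\rho_i(x)/(1-d(x,p_i))$ is at most twice its infimum over $S_i$, and put $r_i=\rho_i(x_i)$. Then $r_i\to0$ and $\cV_i(x_i,r_i)=1-\epsilon_1$. Moreover, for some $L_i\to\infty$,
\begin{align}\label{pick}
B(x_i,L_ir_i)\subset B(p_i,1),\qquad\rho_i\ge r_i/4\ \text{ on }S_i\cap B(x_i,L_ir_i).
\end{align}

Let $L_i\to\infty$ slowly, and choose $T_i$ so that $T_i(b_i-\xi_i)$ is $\epsilon_i'$-splitting on $B(x_i,L_ir_i)$. A subsequence of $(M_i,r_i^{-2}g_i,x_i)$ converges to a blow-up limit $(X',x')$ with Euclidean volume growth. It splits as $X'=\R^{n-2}\times\Sigma'$, and the maps $T_i(b_i-\xi_i)$ converge to the projection.

Let $F$ be the set of points of $\{0\}\times\Sigma'$ whose volume ratio at radius $1/4$ is at least $1-\epsilon_1$. It is closed and contains $x'$. It lies in the open subset $\{\Theta>1-\epsilon_0\}$ of $\{0\}\times\Sigma'$. By the argument of the claim, each point of that open subset is a limit of points of $S_i$, and so lies in $F$ by (\ref{pick}). Hence $F$ is open, and $F=\{0\}\times\Sigma'$.

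By Proposition \ref{smooth}, $X'$ is smooth and Ricci-flat. So $\Sigma'$ is a complete flat surface with quadratic area growth, and $X'=\R^n$. This contradicts $\cV_i(x_i,r_i)=1-\epsilon_1$.
\end{proof}

\begin{proposition}\label{three}
A blow-up limit $X=\R^{n-3}\times C(Z)$ is isometric to $\R^n$.
\end{proposition}

\begin{proof}
Off the axis, tangent cones split off $\R^{n-2}$, so they are Euclidean by Proposition \ref{two}. By Proposition \ref{smooth}, $X$ is smooth and Ricci-flat off the axis. Therefore $Z$ is a closed surface of curvature one, that is, $S^2$ or $\mathbf{RP}^2$. Bru\`e-Pigati-Semola \cite{BPS} proved that $\R^{n-3}\times C(\mathbf{RP}^2)$ is not a non-collapsed limit of manifolds with a lower Ricci bound. So $Z=S^2$.
\end{proof}

This proves Theorem \ref{codim}.

\section{Necks in dimension four}

In this section we prove Theorem \ref{finite}. Let $M$ be as in that theorem, so that $(H_1)$ holds. Constants may now depend on $v$ and $D$. The decomposition into bodies and necks goes back to \cite{AC} and \cite{CN}; see also \cite{JW}. As we have no $C^0$ control of $g$, we carry it out in an auxiliary metric.

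Let $\cV(x,r)$ be the volume ratio relative to constant curvature $-2$, and put
\begin{align*}
\rho(y)=\sup\{r\le\epsilon:\cV(z,r)\ge1-\epsilon\ \text{ for all }z\in B(y,r)\}.
\end{align*}
This function is positive and $1$-Lipschitz.

\begin{lemma}\label{reif}
Given $\kappa>0$, there are $\epsilon,\mu\in(0,\kappa)$ and constants $C_j$ such that $M$ carries a smooth metric $g'$ with the following properties.
\vskip.05in\noindent $(i)$ The injectivity radius is at least $1/\kappa$, $|Riem|\le\kappa$, and $|\nabla^jRiem|\le C_j$.
\vskip.05in\noindent $(ii)$ For each $y$, the distance functions of $g'$ and of $(\mu\rho(y))^{-2}g$ differ by at most $\kappa$ on the ball of radius $1/\kappa$ about $y$, taken in either metric.
\end{lemma}

\begin{proof}
Smooth $\rho$ slightly and consider $(\mu\rho)^{-2}g$. On its balls of radius $\mu^{-1/2}$, the conformal factor is constant up to a factor $1+O(\mu^{1/2})$. By volume rigidity \cite{Col}, every ball of radius $s\le\mu^{-1/2}$ is therefore $\Psi s$-close to a Euclidean ball. Here $\Psi$ denotes quantities that tend to zero with $\epsilon$ and $\mu$.

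We apply the intrinsic Reifenberg construction of \cite[Appendix 1]{CC97}; see also \cite[Theorem 1]{FIKLN}. At each scale $s=2^{-j}s_0$ it gives a manifold $W_j$ of bounded geometry at that scale, with curvature at most $\Psi s^{-2}$, whose distances agree locally with those of $M$ up to $\Psi s$. It also gives diffeomorphisms $W_j\to W_{j+1}$ compatible with these approximations up to $\Psi s$. As $M$ is smooth and closed, one may take $W_j=M$ for large $j$. Choose $s_0$ large in terms of $\kappa$, then $\Psi$ small, and transport the metric of $W_0$ to $M$.
\end{proof}

We fix $\kappa$ to be a small absolute constant. Call $r$ {\it $\delta$-conical at $p$} if
\begin{align*}
r\le\delta^2\quad\text{and}\quad\cV(p,\delta r)-\cV(p,r/\delta)<\delta.
\end{align*}
By monotonicity of $\cV$, the logarithms of the radii $r\le D+1$ that are not $\delta$-conical at $p$ can be covered by $L=L(\delta,D)$ unit intervals.

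\begin{lemma}\label{cone}
There is $\tau>0$ such that for each $\kappa'>0$ and all sufficiently small $\delta$, the following holds whenever $r$ is $\delta$-conical at $p$.
\vskip.05in\noindent $(i)$ If $d(p,y)=r$, then $\rho(y)\ge\tau r$.
\vskip.05in\noindent $(ii)$ $B(p,r/\kappa')$ is $\kappa'r$-close, in the pointed sense, to a ball about the vertex of a cone $C(Y)$ with $\pi_1(Y)$ finite.
\end{lemma}

\begin{proof}
Consider a sequence with $\delta_i\to0$. By \cite{CC96}, a subsequence of $(M_i,r_i^{-2}g_i,p_i)$ converges to a metric cone $C(Y)$, which is a blow-up limit. By \cite{BPS}, $Y$ is homeomorphic to a spherical space form. Tangent cones away from the vertex split off a line, so all such points are regular by Proposition \ref{three}. By volume convergence, $\rho(y_i)/r_i$ is bounded below when $d(p_i,y_i)=r_i$. Both statements follow by contradiction.
\end{proof}

Put $K=2/\tau$. Fix $\kappa'$ much smaller than $\kappa\mu/K$, and then fix $\delta$.

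\begin{lemma}\label{points}
There is a set $P\subset M$ of bounded cardinality such that
\vskip.05in\noindent $(i)$ for distinct $p,p'\in P$, the radius $d(p,p')$ is not $\delta$-conical at $p$, and
\vskip.05in\noindent $(ii)$ the function $\sigma(y)=\min_{p\in P}\big(d(y,p)+\rho(p)\big)$ satisfies $\rho\le\sigma\le(2K+1)\rho$.
\end{lemma}

\begin{proof}
Let $p_1$ minimize $\rho$. Let $p_{j+1}$ minimize $\rho$ among the points $y$ with $d(y,p_l)\ge K\rho(y)$ for all $l\le j$. By compactness the process stops. Then each $y$ has some $p\in P$ with $d(y,p)<K\rho(y)$, which gives $(ii)$. For distinct points of $P$ we have $d(p,p')\ge K\max\{\rho(p),\rho(p')\}$, so Lemma \ref{cone}$(i)$ gives $(i)$.

Thus for each $p\in P$, the numbers $\log d(p,p')$ lie in $L$ unit intervals. We show by induction on $L$ that any finite set with this property has at most $C^L$ points. The case $L=0$ is trivial. Otherwise let $\ell$ be the diameter of the set. By volume doubling, it splits into at most $C$ pieces of diameter at most $\ell/50$. Each point is at distance at least $\ell/2$ from some other point, and the corresponding interval is not needed within its piece. So each piece has the property with $L-1$.
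\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Let $\Lambda\subset\R$ consist of the numbers $\log\rho(p)$ for $p\in P$, together with all $\log r$ such that $r\le D+1$ fails to be $\delta$-conical at some point of $P$. It is covered by boundedly many unit intervals. Let $\Lambda_b$ be its closed $b$-neighborhood, where $b$ is large in terms of $\kappa$, $\mu$ and $K$.

Let $t:M\to\R$ be the mollification of $\log\sigma$ over unit balls of $g'$. By Lemmas \ref{reif} and \ref{points}, $|t-\log\sigma|\le1$, and all $g'$-derivatives of $t$ are uniformly bounded.

We first bound $|\nabla t|$ from below at a point $y$ with $t(y)\notin\Lambda_{b+1}$. Let $r=\sigma(y)$, and let $p\in P$ attain the minimum defining $\sigma(y)$. Since $\log r\notin\Lambda_b$, the radius $r$ is $\delta$-conical at $p$, and $\rho(p)\le e^{-b}r$. Every other point of $P$ has distance from $p$ either at most $e^{-b}r$ or at least $e^br$. Hence
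\begin{align}\label{radial}
\sigma=d(p,\cdot)+O(e^{-b}r)\quad\text{on }B(p,e^{20}r).
\end{align}
The function $(\sigma-r)/(\mu\rho(y))$ is $1$-Lipschitz for the metric $(\mu\rho(y))^{-2}g$. By (\ref{radial}) and Lemma \ref{cone}$(ii)$, it grows at unit rate, up to a small error, along a long approximate segment centered at $y$. The surrounding ball is almost Euclidean. So on $B_{g'}(y,2)$ this function is uniformly close to a linear function of slope one in normal coordinates. It follows that
\begin{align}\label{grad}
|\nabla t|_{g'}(y)\ge\frac{\mu\rho(y)}{2r}\ge\frac{\mu}{4K+2}.
\end{align}

Let $N=t^{-1}(\Lambda_{b+20})$. By Lemma \ref{points}, each set $\{s\le\sigma\le es\}$ is covered by boundedly many unit balls of $g'$. So the same is true of $N$. The boundary of $N$ consists of level sets of $t$, and (\ref{grad}) holds on a neighborhood of it of definite size. Cheeger-Gromov compactness, applied to $g'$ and $t$, shows that $N$ belongs to one of finitely many diffeomorphism types of compact manifolds with boundary.

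By (\ref{grad}), the closure of $M\setminus N$ is a union of products $S\times[0,1]$. Thus $M$ is obtained from $N$ by identifying boundary components in pairs. It remains to show that there are finitely many ways to do so.

Let $S$ be a boundary component, let $y\in S$, and take $r$ and $p$ as above. By (\ref{radial}), $S$ lies in $\{e^{-3}r\le d(p,\cdot)\le e^3r\}$. A loop $\gamma$ in $S$ is close to a loop in the annulus $[e^{-4}r,e^4r]\times Y$ of the cone in Lemma \ref{cone}$(ii)$. Some power of that loop bounds a disc in the annulus. Triangulate the disc finely and transfer its vertices to $M$. Adjacent vertices are then at $g'$-distance less than one, so we can fill in the edges and faces by Lemma \ref{reif}$(i)$.

Hence a power of $\gamma$ is contractible in $\{|t-t(y)|\le10\}$. The component of this set containing $S$ retracts onto $S$, by (\ref{grad}). So every element of $\pi_1(S)$ has finite order. By the prime decomposition and the sphere theorem, $\pi_1(S)$ is finite. By Perelman's theorem \cite{MT}, $S$ is a spherical space form. Such a manifold has only finitely many isotopy classes of diffeomorphisms \cite{McC}, and the theorem follows.
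\end{proof}

\section{The diameter estimate and completion of proof}

\begin{proposition}\label{diameter}
Let $(M^n,g)$ be closed and $k$-admissible, with $k\ge n/2$. If $\sigma_k(A)\ge1$ and $\vol(M)\ge v$, then $\diam(M)\le D(n,v)$.
\end{proposition}

We need a volume inequality obtained by averaging over the geodesic flow. The idea is due to Brown-Freedman \cite{BF}, and a sharp determinant estimate was proved by Kwong \cite{Kwong}; see also \cite{KZ}. The rough form below has a short proof, which we include.

\begin{lemma}\label{det}
If $M^n$ is closed and $Ric>0$, then
\begin{align*}
\vol(M)^2\le(6\pi)^{n/2}\int_M(\det Ric)^{-1/2}\,dv.
\end{align*}
\end{lemma}

\begin{proof}
For a unit vector $\xi$, let $\xi_s$ be its orbit under the geodesic flow, $c(\xi)$ its cut distance, and $j(\xi,t)$ the volume element in polar coordinates. For $t<c(\xi)$, the second variation formula gives
\begin{align*}
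\partial_t\log j\le\frac{n-1}t-\int_0^t\frac{s^2}{t^2}Ric(\xi_s,\xi_s)\,ds.
\end{align*}
Integrating, and then using Jensen's inequality, we find
\begin{align*}
j(\xi,t)&\le t^{n-1}\exp\Big(-\int_0^t\frac{s(t-s)}tRic(\xi_s,\xi_s)\,ds\Big)\\
&\le t^{n-1}\int_0^t\frac{6s(t-s)}{t^3}\,e^{-t^2Ric(\xi_s,\xi_s)/6}\,ds.
\end{align*}
The geodesic flow preserves the Liouville measure on the unit tangent bundle $SM$. Therefore
\begin{align*}
\vol(M)^2=\int_{SM}\int_0^{c(\xi)}j\,dt\,d\xi\le\int_{SM}\int_0^\infty t^{n-1}e^{-t^2Ric(\xi,\xi)/6}\,dt\,d\xi.
\end{align*}
On each tangent space the right side is a Gaussian integral, which gives the stated bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{diameter}]
If $k>n/2$, then $Ric\ge cg$ by \cite{GVW}, and Myers' theorem applies. So let $k=n/2$. Let $\beta>0$ be the least eigenvalue of $Ric$, and put $\omega=\min\{\beta,1\}$.

By \cite{GVW}, if $A\in\overline{\Gamma}{}_{n/2}^+$ and $Ric$ has a zero eigenvalue, then the other eigenvalues are equal. By compactness, the second eigenvalue of $Ric$ is therefore at least $cR$. The segment from $A$ to $A-\frac\beta{2(n-1)}g$ meets $\partial\Gamma_k^+$, where $\sigma_k=0$. Hence $1\le\sigma_k(A)\le C\beta R^{k-1}$, and in particular $R\ge c$. It follows that
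\begin{align*}
\det Ric\ge c\beta R^{n-1}\ge cR^k\ge c/\omega.
\end{align*}
Lemma \ref{det} now gives
\begin{align}\label{volomega}
v\le\vol(M)\le C\Big(\frac1{\vol(M)}\int_M\omega\,dv\Big)^{1/2}.
\end{align}

Let $D=\diam(M)$, which we may assume is large, and use polar coordinates at a point $p$. Along any minimizing geodesic $\int\omega\,dt\le C$. This follows from $\omega\le1$ and the second variation formula, with a test function equal to $1$ except within unit distance of the ends. Since $j^{1/(n-1)}$ is concave in $t$, we also have $\max_tj\le n\,c(\xi)^{-1}\int_0^{c(\xi)}j\,dt$. So the directions with $c(\xi)\ge\sqrt D$ contribute at most $CD^{-1/2}\vol(M)$ to $\int_M\omega\,dv$.

The other directions contribute at most $\vol B(p,\sqrt D)$. This ball lies in an annulus of width $2\sqrt D$ centered at a point whose distance from $p$ is at least $D/2$. By the Bishop-Gromov theorem, its volume is also at most $CD^{-1/2}\vol(M)$. Now (\ref{volomega}) gives $v\le CD^{-1/4}$.
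\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
The metrics satisfy $(H_0)$, and their diameters are bounded by Proposition \ref{diameter}. By Gromov's compactness theorem a subsequence converges, and by volume comparison it is non-collapsed. Theorem \ref{codim} applies to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
By \cite{CGY1} and \cite{CGY2}, the class $[g]$ contains a $2$-admissible metric with $\sigma_2(A)=1$. Its volume is the conformal invariant $\int\sigma_2(A)\,dv$, which is at least $a$. By Proposition \ref{diameter} its diameter is at most $D(4,a)$. So Theorem \ref{finite} leaves only finitely many diffeomorphism types.

In particular, the Euler characteristic $\chi(M)$ is bounded in terms of $a$. The Chern-Gauss-Bonnet formula
\begin{align*}
8\pi^2\chi(M)=\int_M\Big(\frac14|W|^2+4\sigma_2(A)\Big)dv
\end{align*}
then gives $\int_M|W|^2dv\le32\pi^2\chi(M)\le C(a)$.
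\end{proof}

\end{document}
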